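\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem*{evertse}{Theorem (Evertse)}
\newtheorem*{conjA}{Conjecture A}
\newtheorem*{conjB}{Conjecture B}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Transcendental dynamical degrees in every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the quadratic map $(x,y)\mapsto (y(x+y)/x,\,1/x)$ has a transcendental dynamical degree. We give similar maps of every degree $d\ge2$, in every dimension $N\ge2$ and over every field, as well as a cubic Cremona transformation of $\PP^3$ and a quadratic one of $\PP^7$.
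\end{abstract}
\maketitle

\section*{Introduction}

Let $f:\PP^N\dashrightarrow\PP^N$ be a dominant rational map. We write $\deg f$ for the degree of the coprime homogeneous polynomials that define it, $e$ for its topological degree, and $\lambda_1=\lim_n(\deg f^n)^{1/n}$ for its first dynamical degree. This number is a birational invariant. The usual way to compute it is to look for a model of the following kind.

\begin{definition}
A dominant rational self-map $f$ of a smooth projective variety is \emph{algebraically stable} (AS) if $(f^n)^*=(f^*)^n$ on the N\'eron--Severi group for all $n\geq 1$.
\end{definition}

For an AS map, $\lambda_1$ is an eigenvalue of an integer matrix. Diller and Favre \cite{DF} found an AS model for every birational surface map. Favre \cite{Fa} then showed that a monomial map of the plane has none when its matrix acts on directions by an irrational rotation. These maps satisfy $\lambda_1^2=e$, and he proposed the following two statements for rational maps of $\PP^2$. The second was also put forward by Bellon and Viallet \cite{BV}.

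\begin{conjA}
If $\lambda_1^2>e$, then $f$ has an AS lift to a ramified cover of a birational model of $\PP^2$.\footnote{The hypothesis is printed as $e^2<\lambda_1$ in the introduction of \cite{Fa}. We use the inequality under which Section 2 of that paper is written.}
\end{conjA}

\begin{conjB}
The number $\lambda_1$ is an algebraic integer.
\end{conjB}

Bell, Diller and Jonsson \cite{BDJ} disproved both, in characteristic different from $2$. They compose one of Favre's monomial maps with a birational involution. The result preserves $dx\wedge dy/xy$ up to a constant factor, and has degree $10$ for the matrix of multiplication by $1+2i$. Together with Krieger \cite{BDJK}, they obtained birational examples in dimension at least $3$, from monomial maps with large exponents. These constructions leave open whether the conjectures hold in low degree, and in particular for quadratic maps.

We show that they hold in no degree $d\geq 2$. Consider the plane maps
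\[
f_d[X:Y:Z]=\big[\,Y(X+Y)^{d-1}:Z^2(X+Y)^{d-2}:X^{d-1}Z\,\big].
\]
The first of them is
\[
f_2(x,y)=\Big(\frac{y(x+y)}{x},\ \frac1x\Big),
\]
which amounts to the recurrence $x_{n+1}x_nx_{n-1}^2=1+x_nx_{n-1}$.

\begin{maintheorem}\leavevmode
\begin{enumerate}
\item Over any field and for every $d\ge2$, the number $\lambda_1(f_d)$ is transcendental. For all $N\ge2$ and $d\ge2$, there is a dominant rational self-map of $\PP^N$ of degree $d$, defined over the prime field, whose first dynamical degree is transcendental.
\item There is a \emph{birational} self-map of $\PP^N$ of degree $d$, defined over $\QQ$, whose first dynamical degree is transcendental, whenever $N\ge3$ and $d\ge3$, or $N\ge7$ and $d=2$.
\end{enumerate}
\end{maintheorem}

\begin{remark}
Part (1) is optimal, since $\lambda_1$ is an integer when $N=1$ or $d=1$. The map $f_2$ has $e=2$, the least value allowed by \cite{DF}. Its dynamical degree is $1.558\ldots$, so $\lambda_1^2>e$. Over $\CC$, a lift to a generically finite cover has the same $\lambda_1$ (see \cite{DN}), so it cannot be AS. Both conjectures therefore fail for $f_2$. Unlike the maps of \cite{BDJ}, it preserves no rational two-form (Example~\ref{ex:form}).

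Part (2) is not quite complete. Dimension $2$ is excluded by \cite{DF}, but we do not decide the case of quadratic Cremona transformations in dimensions $3$ to $6$.
\end{remark}

The map $f_d$ acts on monomial valuations by a piecewise linear map with two pieces, one of which is a quarter turn. Two quarter turns give $-\mathrm{id}$, which commutes with the other piece. The first return map to a half-plane is therefore an irrational rotation, with return times $1$ and $3$, and $1/\lambda_1$ solves an equation involving Hecke--Mahler series in two variables. This is close in spirit to Boshernitzan's circle maps \cite{Bo}, whose break points lie on one orbit.

We follow \cite{BDJ} in deriving a power series equation for $\lambda_1$ and then applying Evertse's theorem on $S$-units. The action on monomial valuations was studied by Diller and Lin \cite{DL}, and computing degrees along the orbits of contracted hypersurfaces is a classical method (see \cite{BK,ASW}). Sections 1 and 2 contain the two general tools, Sections 3 and 4 prove the theorem, and we end with some examples.

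\section{Valuations and degrees}

Degrees do not change under field extension, so we work over an algebraically closed field $K$. Let $\TT\subset\PP^N$ be the torus with coordinates $x_1,\dots,x_N$. Valuations of $K(x_1,\dots,x_N)$ are taken trivial on $K$. We put
\[
\trop\nu=(\nu(x_1),\dots,\nu(x_N)),\qquad f_*\nu(\varphi)=\nu(\varphi\circ f).
\]
For an integer matrix $R$, we denote by $x^R$ the point whose coordinates are the monomials given by the rows of $R$. For $v\in\ZZ^N$, we write $a^v=(a^{v_1},\dots,a^{v_N})$.

Fix a primitive linear form $\ell$ on $\ZZ^N$, and let $\chi$ be the corresponding monomial. We consider dominant maps
\begin{equation}\label{eq:form}
f(x)=x^R\cdot\prod_{i\in I}(\chi+c_i)^{v_i},
\end{equation}
where $I$ is finite and nonempty, the $c_i\in K^*$ are distinct, and the $v_i\in\ZZ^N$ are nonzero. Set
\[
E_i=\{\chi=-c_i\},\qquad \psi(u)=\max(-\ell(u),0),\qquad T(u)=Ru-\psi(u)\sum_iv_i .
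\]
Each $E_i$ is irreducible, and $\trop f_*\ord_{E_i}=v_i$.

Call a valuation $\nu$ \emph{free} if each of the valuations $\nu_n=f^n_*\nu$, $n\ge0$, satisfies
\[
\nu_n(\chi+c_i)=\min(\nu_n(\chi),0)\quad\text{for all }i.
\]
In that case $\trop\nu_n=T^n(\trop\nu)$. Finally, put
\[
B(t)=\sum_{n\ge0}\sum_{i\in I}\psi(T^nv_i)\,t^{n+1}.
\]

\begin{proposition}\label{prop:degree}
Assume the following.
\begin{itemize}
\item[(a)] The morphism $f:\TT\setminus\bigcup E_i\to\TT$ has finite fibres.
\item[(b)] The valuations $f_*\ord_{E_i}$, and the orders of vanishing along the $N+1$ coordinate hyperplanes, are free.
\item[(c)] There is $\varrho>0$ such that $T^nu=O(\varrho^n)$ for every $u$, and $B(1/\varrho)=+\infty$.
\end{itemize}
Then $\lambda_1(f)=1/\tau$, where $\tau$ is the unique solution of $B(\tau)=1$ in $(0,1/\varrho)$.
\end{proposition}

\begin{proof}
For a prime divisor $D\subset\PP^N$, put $u_n(D)=\trop f^n_*\ord_D$. If $D$ is a coordinate hyperplane, then $u_n(D)=T^nu_0(D)$ by (b). We denote by $W$ the set of these $N+1$ vectors $u_0(D)$.

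Suppose that $D$ meets $\TT$. By (a), its successive images are hypersurfaces meeting $\TT$, until one of them is some $E_i$, if this ever happens. Up to that time $u_n(D)=0$. If it happens at time $j$, then $f^j_*\ord_D=m_D\ord_{E_i}$ with $m_D\ge1$, and (b) gives
\[
u_n(D)=m_D\,T^{n-1-j}v_i\qquad(n>j).
\]
Let $a_{i,j}$ be the sum of $m_D\deg D$ over the divisors that first reach $\bigcup E_{i'}$ at time $j$, and do so along $E_i$.

The divisor of $(\chi+c_i)\circ f^n$ has degree zero. Its order along $D$ is $m_D$ if $D$ is counted in $a_{i,n}$, in which case $u_n(D)=0$. For every other $D$, it is $-\psi(u_n(D))$. Hence
\begin{equation}\label{eq:an}
a_{i,n}=\sum_D\psi(u_n(D))\deg D .
\end{equation}
This number does not depend on $i$, and we call it $a_n$.

Next, write $x_k\circ f^n=F_k/F_0$, with $F_0,\dots,F_N$ coprime homogeneous polynomials. Then $\ord_DF_0$ is the maximum of $0$ and the coordinates of $-u_n(D)$. Since $\sum_Du_n(D)\deg D=0$, we may add a linear form and obtain
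\begin{equation}\label{eq:deg}
\deg f^n=\sum_D\kappa(u_n(D))\deg D,\qquad
\kappa(u)=\frac{u_1+\dots+u_N}{N+1}-\min(0,u_1,\dots,u_N).
\end{equation}
The function $\kappa$ is positive away from the origin.

For $\phi\in\{\psi,\kappa\}$, put
\[
A_\phi=\sum_{n\geq0}\sum_{w\in W}\phi(T^nw)t^n,\qquad B_\phi=\sum_{n\geq0}\sum_{i\in I}\phi(T^nv_i)t^{n+1},
\]
so that $B_\psi=B$. With $a(t)=\sum a_nt^n$, formulas \eqref{eq:an} and \eqref{eq:deg} read $a=A_\psi+Ba$ and $\sum\deg(f^n)t^n=A_\kappa+B_\kappa a$. Thus
\begin{equation}\label{eq:series}
\sum_{n\ge0}\deg(f^n)\,t^n=A_\kappa+\frac{B_\kappa A_\psi}{1-B}.
\end{equation}
The four series on the right have nonnegative coefficients and converge for $|t|<1/\varrho$. We have $B_\kappa\ne0$. Also $A_\psi\neq0$, since the vectors of $W$ span $\RR^N$ and add up to zero. By (c), $B$ increases from $0$ to $+\infty$ on $[0,1/\varrho)$. So \eqref{eq:series} converges for $0<t<\tau$ and diverges at $\tau$.
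\end{proof}

\section{Hecke--Mahler series}

Let $k$ be a number field, with absolute values $|\cdot|_v$ normalised so that the product formula holds and $|\cdot|_v$ is the square of the modulus at a complex place. Let $S$ be a finite set of places containing the infinite ones. We use the following result (\cite[Theorem 2]{Ev}, see also \cite[Proposition 6.2.1]{EG}).

\begin{evertse}
Given $m\ge1$ and $\varepsilon>0$, there is $c>0$ with the following property. Let $z_1,\dots,z_m$ be $S$-integers with no vanishing nonempty subsum, and put $H=\prod_{v\in S}\max_i|z_i|_v$. Then for every $w\in S$,
\[
\max_i|z_i|_w\le c\,|z_1+\dots+z_m|_w\;H^\varepsilon\prod_{i}\prod_{v\in S}|z_i|_v .
\]
\end{evertse}

We also use the finiteness theorem for $S$-unit equations \cite{Ev,EG}: if $m$ $S$-units add up to zero and no proper nonempty subsum vanishes, their ratios lie in a finite set depending only on $k$, $S$ and $m$.

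The transcendence of a single value $\sum x^ny^{\lfloor n\theta+b\rfloor}$ goes back to Mahler for quadratic $\theta$, and is proved in general by Bugeaud and Laurent \cite{BL}. We need a linear combination of such values. The proof below follows the method of \cite{CZ,BDJ,BL}.

\begin{proposition}\label{prop:trans}
Let $\theta\in(0,1)$ be irrational, $b\in\RR$, and $h_n=\lfloor n\theta+b\rfloor$. Let $y\ne0,1$ be a real algebraic number. Let $x_1,\dots,x_r$ and $c_1,\dots,c_r$ be nonzero algebraic numbers, with $r\ge2$, such that:
\begin{itemize}
\item $\gamma_j:=|x_j|\,|y|^\theta<1$ for all $j$;
\item $x_2=\bar x_1$, and $x_1/\bar x_1$ is not a root of unity;
\item $x_j/\bar x_j$ is a root of unity for $j\ge3$.
\end{itemize}
Then $\sum_{j}c_j\sum_{n\ge0}x_j^ny^{h_n}$ is transcendental.
\end{proposition}

\begin{proof}
Put $H_j=\sum_nx_j^ny^{h_n}$ and $\gamma=\max\gamma_j$. Suppose that $c_0=\sum c_jH_j$ is algebraic. Choose a number field $k\subset\CC$ and a set $S$ such that $c_0$ is an $S$-integer, while $y$, $1-y^{-1}$ and the $x_j,c_j$ ($1\le j\le r$) are $S$-units.

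\smallskip
\emph{A lacunary identity.} Let $p/q$ be a convergent of $\theta$ with $\delta=q\theta-p>0$. Let $P/Q$ be the next convergent, so that $\delta'=P-Q\theta\in(0,\delta)$. We let $q$ tend to infinity.

Consider the integers $n$ for which the fractional part $\{n\theta+b\}$ is less than $\delta$. Two of them differ by at least $Q$, by the best approximation property of convergents. If $n$ is one of them, then so is $n+Q$ or $n+Q+q$, according to whether $\{n\theta+b\}\ge\delta'$ or not. List those that are at least $q$ as $n_1<n_2<\cdots$. Then
\begin{equation}\label{eq:gaps}
n_{i+1}-n_i\ge Q,\qquad q+(i-1)Q\le n_i\le(2i+1)Q .
\end{equation}
For $n\ge q$, the integer $h_n-h_{n-q}-p$ is $1$ if $n$ is one of the $n_i$, and $0$ otherwise. With $m_j=x_j^qy^p$, this gives
\[
(1-m_j)H_j=\sum_{n<q}x_j^ny^{h_n}+(1-y^{-1})\sum_{i\ge1}x_j^{n_i}y^{h_{n_i}} .
\]
Multiplying the relation $c_0=\sum c_jH_j$ by $\prod_j(1-m_j)$, we get
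\begin{equation}\label{eq:lac}
A=\sum_{i\ge1}\ \sum_{j=1}^r\ \sum_{L\subset\{1,\dots,r\}\setminus\{j\}}z_{i,j,L},
\end{equation}
where
\begin{align*}
A&=c_0\prod_j(1-m_j)-\sum_jc_j\prod_{l\ne j}(1-m_l)\sum_{n<q}x_j^ny^{h_n},\\
z_{i,j,L}&=(-1)^{|L|}(1-y^{-1})\,c_j\,x_j^{n_i}y^{h_{n_i}}\prod_{l\in L}m_l .
\end{align*}
The number $A$ is an $S$-integer and the $z_{i,j,L}$ are $S$-units. There is a constant $C>1$, independent of $q$ and $i$, such that
\[
|A|_v\le C^{Q/|S|},\qquad |z_{i,j,L}|_v\le C^{iQ/|S|}\qquad(v\in S).
\]
In $\CC$ we have
\begin{equation}\label{eq:size}
|z_{i,j,L}|\asymp\gamma_j^{n_i}\prod_{l\in L}\gamma_l^q .
\end{equation}

Fix $i_0\ge2$, and then $J\ge i_0$, such that
\[
\gamma^{i_0-1}C^{|S|}<1,\qquad C\le\gamma^{-J/4},\qquad \gamma^{J/2}<\gamma_1^{2i_0+1}.
\]
Implied constants may now depend on $J$, but not on $q$. Let $\mathcal Z$ be the list formed by the $z_{i,j,L}$ with $i\le J$, together with $-A$ if $A\neq0$. Every sublist has $H\le C^{JQ}$. By \eqref{eq:gaps}--\eqref{eq:size}, the sum of $\mathcal Z$ is $O(\gamma^{JQ})$. We single out the term $z^*=z_{i_0,1,\emptyset}$.

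\smallskip
\emph{The term $z^*$ lies in a vanishing subsum.} Remove from $\mathcal Z$ a maximal sublist with sum zero, possibly empty. What remains has the same sum and no vanishing subsum. Apply Evertse's theorem to it at the place $k\subset\CC$, with $C^\varepsilon=\gamma^{-1/2}$. Each remaining term $z$ satisfies
\[
|z|^2\ll\gamma^{2JQ}\,\gamma^{-JQ/2}\,C^Q\le\gamma^{5JQ/4}.
\]
But $|z^*|\gg\gamma_1^{(2i_0+1)Q}>\gamma^{JQ/2}$. So for large $q$ the term $z^*$ has been removed. It therefore belongs to a minimal nonempty sublist $\mathcal Z'$ with sum zero.

\smallskip
\emph{The list $\mathcal Z'$ does not contain $-A$.} Otherwise the other terms of $\mathcal Z'$ are $S$-units with sum $A$ and no vanishing subsum. Evertse's theorem with $\varepsilon=1/J$ gives $|z^*|_v\ll C^{2Q}$ for all $v\in S$. The product formula then yields
\[
1=\prod_{v\in S}|z^*|_v\ll\gamma^{2(i_0-1)Q}\,C^{2|S|Q},
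\]
which is false for large $q$.

\smallskip
\emph{Conclusion.} Thus $\mathcal Z'$ consists of $S$-units. Passing to a subsequence of convergents, we find a fixed index $(i,j,L)\ne(i_0,1,\emptyset)$ such that $z_{i,j,L}/z^*$ is a nonzero constant.

Let $\alpha_1,\alpha_2$ be the exponents of $x_1,x_2$ in the formula for $z_{i,j,L}$. Divide the constant ratio by its complex conjugate. As $y$ is real, we see that $(x_1/\bar x_1)^{\alpha_1-\alpha_2-n_{i_0}}$ takes finitely many values. Hence
\[
\alpha_1-\alpha_2=n_{i_0}+O(1).
\]
If $j\ne1$, then $\alpha_1\le q\le n_{i_0}-Q$, which is impossible. So $j=1$ and $n_i\ge n_{i_0}-O(1)$. By \eqref{eq:size}, the ratio $z_{i,1,L}/z^*$ tends to zero unless $L=\emptyset$. Finally, if $L=\emptyset$, then $n_i=n_{i_0}+O(1)$, and \eqref{eq:gaps} forces $i=i_0$. This is a contradiction.
\end{proof}

\section{The case of the plane}

Put $k=d-1\ge1$ and $\chi=y/x$. In affine coordinates $f=f_d$ is
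\[
(x',y')=\big(y(1+\chi)^k,\ x^{-1}(1+\chi)^{k-1}\big).
\]
This has the form \eqref{eq:form}, with one curve $E=\{x+y=0\}$ and
\[
\ell(u)=u_2-u_1,\qquad R=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad v=(k,k-1).
\]
Hence $T=R$ on $\{\ell\ge0\}$, while on $\{\ell\le0\}$ it is given by
\[
M=\begin{pmatrix}-k&k+1\\-k&k-1\end{pmatrix},\qquad \operatorname{tr}M=-1,\quad\det M=2k .
\]
The eigenvalues of $M$ are $\zeta=\frac12(-1+i\sqrt{8k-1})$ and $\bar\zeta$. The trace of $\zeta/\bar\zeta$ is $\frac1{2k}-2\notin\ZZ$, so $\zeta/\bar\zeta$ is not a root of unity. We write $\zeta=|\zeta|e^{i\pi\theta}$, with $\theta\in(0,1)$ irrational.

We now check the hypotheses of Proposition~\ref{prop:degree}. We have
\[
x'y'=\chi(1+\chi)^{2k-1},\qquad x=(1+\chi)^{k-1}/y'.
\]
This proves (a), and shows that $e=2k$.

For (b), let $\nu_u$ be the monomial valuation of weight $u\neq0$. It satisfies $\nu_u(1+\chi)=\min(\ell(u),0)$. The initial forms of $(x',y')$ for $\nu_u$ are
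\[
(y,x^{-1}),\qquad (y\chi^k,x^{-1}\chi^{k-1}),\qquad (x',y'),
\]
according to whether $\ell(u)$ is positive, negative or zero. In each case they are algebraically independent, so $f_*\nu_u=\nu_{T(u)}$. Thus monomial valuations are free. This covers the three coordinate lines.

The valuation $f_*\ord_E$ is also monomial. Indeed, its weight is $v$, and the monomials of value zero are the powers of $x'^{\,k-1}/y'^{\,k}=x^ky^{k-1}$. This function restricts to $\pm x^{2k-1}$ on $E$, so its powers have linearly independent residues, and no cancellation can occur in a polynomial. This proves (b).

\smallskip
It remains to understand the orbits of $T$. Let $\mathcal H$ be the half-open half-plane $\{\ell<0\}\cup\RR_{>0}(1,1)$. Then $\RR^2\setminus\{0\}$ is the disjoint union of $\mathcal H$ and $-\mathcal H$. On $\mathcal H$ we have $T=M$ and $\psi=-\ell$. On $-\mathcal H$ we have $T=R$ and $\psi=0$.

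\begin{lemma}\label{lem:return}
Let $u\in\mathcal H$. If $Mu\in\mathcal H$, the orbit of $u$ returns to $\mathcal H$ at time $1$, at the point $Mu$. Otherwise it first returns at time $3$, at the point $-Mu$.
\end{lemma}

\begin{proof}
The matrices $M$ and $R$ agree on $\{\ell=0\}$ and both preserve orientation, so $M\mathcal H=R\mathcal H$. The set $\mathcal H$ consists of the vectors with argument in $(-\frac{3\pi}4,\frac\pi4]$, and $R$ is the rotation by $-\frac\pi2$. So if $Mu\notin\mathcal H$, its argument lies in $(\frac{3\pi}4,\frac{5\pi}4]$. Then $T^2u=RMu$ has argument in $(\frac\pi4,\frac{3\pi}4]$, and is still in $-\mathcal H$. Hence $T^3u=R^2Mu=-Mu$, which is in $\mathcal H$.
\end{proof}

Define a real linear isomorphism $z:\RR^2\to\CC$ by
\[
\im z(u)=-\ell(u),\qquad \im(\zeta z(u))=-\ell(Mu).
\]
The Cayley--Hamilton theorem gives $z(Mu)=\zeta z(u)$. One checks that $z(1,1)>0$, so $\mathcal H=\{0\le\arg z<\pi\}$.

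Let $u\in\mathcal H$, and write $\arg z(u)=\pi b$ and $h_n=\lfloor n\theta+b\rfloor$. Then $M^nu\in(-1)^{h_n}\mathcal H$, and $h_{n+1}-h_n\in\{0,1\}$. By Lemma~\ref{lem:return}, the $n$-th return of $u$ to $\mathcal H$ takes place at time $n+2h_n$, at the point $(-1)^{h_n}M^nu$.

Every nonzero vector enters $\mathcal H$ in at most two steps, and $R$ is an isometry. It follows that $T^nu=O(\varrho^n)$ for all $u$, with $\varrho=|\zeta|^{1/(1+2\theta)}$.

Now take $u=v$, which lies in $\mathcal H$. The number $z_0=z(v)$ is algebraic and nonzero, and
\begin{equation}\label{eq:B}
B(t)=t\sum_{n\ge0}\im(z_0\zeta^n)\,t^n\,(-t^2)^{h_n}.
\end{equation}
At $t=1/\varrho$, the $n$-th term is comparable to $|\sin\pi(n\theta+b)|$, which does not tend to zero. So (c) holds, and $\lambda_1(f_d)=1/\tau$ with $B(\tau)=1$ and $0<\tau<1/\varrho$.

Suppose that $\tau$ is algebraic. Apply Proposition~\ref{prop:trans} with
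\[
x_1=\zeta\tau,\qquad x_2=\bar\zeta\tau,\qquad y=-\tau^2 .
\]
This is allowed, because $\gamma_1=\gamma_2=|\zeta|\tau^{1+2\theta}<1$. By \eqref{eq:B}, the number $B(\tau)$ is transcendental, which is absurd. Hence $\lambda_1(f_d)$ is transcendental.

\smallskip
To raise the dimension, take the product with the identity of an affine space. Since $\deg f^n\le\deg(f\times\mathrm{id})^n\le\deg f^n+1$, the number $\lambda_1$ does not change. The degree does not change either, because the last homogeneous component of $f_d$ is divisible by the homogenising variable. This proves part (1) of the theorem.

\section{The birational case}

We work in characteristic zero and put $\mu(s)=(s+1)/(s-1)$. For $k\ge1$, consider
\begin{align*}
g_k(x_0,x_1,x_2)&=\big(x_1,\ x_2,\ x_0x_1^{-1}\mu(x_1)^k\big),\\
g(x_0,x_1,x_2,y_0,y_1,y_2,y_3)&=\big(x_1,\ x_2,\ \mu(y_3)\,x_0^{-1}x_1^{-1},\ y_1,\ y_2,\ y_3,\ x_0y_0\big).
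\end{align*}
These maps are birational. The map $g_k$ has degree $k+2$ on $\PP^3$, as it is given by
\[
\big[x_1^2(x_1-w)^k:x_1x_2(x_1-w)^k:x_0w(x_1+w)^k:wx_1(x_1-w)^k\big].
\]
For $g$, replace $x_0,x_1,x_2$ by the birational coordinates
\[
z_0=\frac{y_0+1}{x_0},\qquad z_1=\frac{y_1+1}{x_1},\qquad z_2=\frac{y_2+1}{x_0x_2}.
\]
Then $z_0'=z_1$, $z_1'=x_0z_2$ and $z_2'=x_0(y_3-1)$, where $x_0=(y_0+1)/z_0$. So $g$ is conjugate to the quadratic map of $\PP^7$
\[
\big[z_0z_1:(y_0+w)z_2:(y_0+w)(y_3-w):z_0y_1:z_0y_2:z_0y_3:(y_0+w)y_0:z_0w\big].
\]
In both cases the last component is divisible by $w$, so we can raise the dimension as before. Part (2) of the theorem thus reduces to the next statement.

\begin{proposition}
The numbers $\lambda_1(g_k)$ and $\lambda_1(g)$ are transcendental.
\end{proposition}

\begin{proof}
Let $f$ be one of these maps. It reads $f(x)=x^R\mu(\chi)^v$, where $\chi=x_1$ and $v=(0,0,k)$ for $g_k$, while $\chi=y_3$ and $v=(0,0,1,0,0,0,0)$ for $g$. This is \eqref{eq:form} with two hypersurfaces $\{\chi=\mp1\}$ and vectors $\pm v$. Hence $T=R$ is linear, and
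\[
B(t)=\sum_{n\ge0}|s_n|\,t^{n+1},\qquad s_n=\ell(R^nv).
\]
Hypothesis (a) holds, as $f$ is injective on $\TT\setminus\{\chi=\pm1\}$.

\smallskip
\emph{The sequence $s_n$.} The characteristic polynomial of $R$ is $t^3+t-1$ for $g_k$, and $(t^3+t+1)(t^4-1)$ for $g$. In both cases the roots are simple. The cubic factor is irreducible, with a real root of modulus less than $1$ and two roots $\zeta,\bar\zeta$ of modulus greater than $1$.

Its Galois group is $\mathfrak S_3$. So an equality $\zeta^n=\bar\zeta^n$ with $n\geq1$ would force all three roots to have the same modulus. Thus $\zeta/\bar\zeta$ is not a root of unity, and we may write $\zeta=|\zeta|e^{i\pi\theta}$ with $\theta\in(0,1)$ irrational.

The sequence $s_n$ for $g_k$, and the sequence $s_{n+4}-s_n$ for $g$, is a nonzero integer solution of the cubic recurrence. By irreducibility it involves all three roots. Therefore
\begin{equation}\label{eq:sn}
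s_n=\im(\beta\zeta^n)+\sum_{j\ge3}\beta_j\zeta_j^n ,
\end{equation}
where $\beta$ and the $\beta_j$ are nonzero algebraic numbers, and each $\zeta_j$ is real or equal to $\pm i$, with $0<|\zeta_j|\le1$. This gives (c) with $\varrho=|\zeta|$.

It also shows that $\ell R^n$ is not a multiple of $\ell$ for any $n\ge1$. Indeed, $\ell R^n=c\,\ell$ would give $s_{m+n}=c\,s_m$ for all $m$, hence $\zeta^n=c=\bar\zeta^n$.

\smallskip
\emph{Hypothesis} (b). The point is that $\mu\equiv1$ modulo $2$. Let $D$ be a coordinate hyperplane or one of the hypersurfaces $\{\chi=\mp1\}$. We choose a local equation $\sigma$ of $D$, and write $\QQ(D)=\QQ(\xi_1,\dots,\xi_{N-1})$, as follows.
\begin{itemize}
\item If $D$ is a coordinate hyperplane, take monomial coordinates $\xi_1,\dots,\xi_{N-1},\sigma$ on $\TT$. Then $x=\alpha\,\sigma^{u_0}$, where the entries of $\alpha$ are monomials in $\xi$. Put $n_0=0$.
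\item If $D=\{\chi=\mp1\}$, take $\sigma=\mu(\chi)^{\pm1}$, and let the $\xi_i$ be the coordinates other than $\chi$. Let $\alpha$ be the generic point of $D$. Then $f(x)=\alpha^R\sigma^{\pm v}(1+O(\sigma))$. Put $n_0=1$.
\end{itemize}
Give $\QQ(\xi)$ the Gauss extension of the $2$-adic valuation. Its residue field is $\mathbb F_2(\xi)$.

We claim that, for $n\ge n_0$,
\[
f^n(x)=\alpha_n\,\sigma^{u_n}(1+O(\sigma)),\qquad u_n=R^{n-n_0}u_{n_0},
\]
where the entries of $\alpha_n$ are $2$-adic units with the same reductions as those of $\alpha^{R^n}$. This is true for $n=n_0$. Assume it for $n$.

If $\ell(u_n)\ne0$, then $\mu(\chi\circ f^n)=\pm1+O(\sigma)$.

If $\ell(u_n)=0$, then $\chi(\alpha_n)$ has the same reduction as $\alpha^{\ell R^n}$. This reduction is a nonconstant monomial in $\xi$. In the first case the reason is that the nonzero form $\ell R^n$ vanishes on $u_0$. In the second, it is that $\ell R^n$ is not a multiple of $\ell$. Hence $\chi(\alpha_n)\ne\pm1$, and
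\[
\mu(\chi(\alpha_n))=1+\frac2{\chi(\alpha_n)-1}
\]
is a unit that reduces to $1$.

In either case $\mu(\chi\circ f^n)$ has order zero in $\sigma$, and its leading coefficient reduces to $1$. The claim follows for $n+1$. Along the way we have shown that $\chi(\alpha_n)\neq\pm1$ whenever $\ell(u_n)=0$. This says that $f^{n_0}_*\ord_D$ is free, which is (b).

\smallskip
\emph{Conclusion.} By Proposition~\ref{prop:degree}, $\lambda_1(f)=1/\tau$ with $B(\tau)=1$ and $0<\tau<1/|\zeta|$.

The difference $\beta\zeta^n-\bar\beta\bar\zeta^n$ vanishes for at most one $n$. Evertse's theorem, applied to these two terms, gives $|\im(\beta\zeta^n)|\ge|\zeta|^{n/2}$ for large $n$. Write $\arg\beta=\pi b$ and $h_n=\lfloor n\theta+b\rfloor$. By \eqref{eq:sn}, we have $|s_n|=(-1)^{h_n}s_n$ for large $n$. So $B(t)$ differs from $t\sum_n s_nt^n(-1)^{h_n}$ by a polynomial with integer coefficients.

If $\tau$ were algebraic, we could apply Proposition~\ref{prop:trans} with $y=-1$, $x_1=\zeta\tau$, $x_2=\bar\zeta\tau$ and $x_j=\zeta_j\tau$. Then $B(\tau)$ would be transcendental, a contradiction.
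\end{proof}

\section{Some examples}

\begin{example}
For $f_2$, the orbit of $v=(1,0)$ under $T$ begins
\[
(1,0),\ (-1,-1),\ (-1,1),\ (1,1),\ (1,-1),\ (-3,-1),\ (-1,3),\ (3,1),\ (-1,-3),\ \dots
\]
Formula \eqref{eq:series} gives the degrees $\deg f_2^n=1,2,3,5,8,12,19,29,46,\dots$, in every characteristic. The dynamical degree is $1/\tau=1.558\ldots$, where $\tau$ is the positive root of
\[
t+2t^5+2t^8+2t^9+6t^{12}+2t^{15}+10t^{16}+14t^{19}+6t^{20}+34t^{23}+\dots=1 .
\]
\end{example}

\begin{example}\label{ex:form}
Over $\CC$, there is no nonzero rational two-form $\omega$ with $f_2^*\omega=c\,\omega$ for a constant $c$.

Suppose there is one, and write $\omega=\varphi\,dx\wedge dy/xy$. A direct computation turns the relation into
\begin{equation}\label{eq:omega}
(\varphi\circ f_2)\,J(\chi)=c\,\varphi,\qquad J(\chi)=\frac{1+2\chi}{1+\chi}.
\end{equation}
The map $T$ is a bijection, and it has no periodic ray because $\theta$ is irrational. So the vectors $u_n=T^n(-1,-1)$, $n\in\ZZ$, span distinct rays. Only $u_0$ and $u_2=(1,1)$ lie on $\{\ell=0\}$.

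Let $\varphi_n$ be the initial form of $\varphi$ for the weight $u_n$. It is a monomial, up to a constant, for all but finitely many $n$. For $n\ne0,2$, the initial form of $f_2$ is a dominant monomial map and that of $J(\chi)$ is constant. So for such $n$, equation \eqref{eq:omega} shows that $\varphi_n$ is a monomial if and only if $\varphi_{n+1}$ is. Hence $\varphi_0$ and $\varphi_3$ are monomials.

Now iterate \eqref{eq:omega} three times and take initial forms for the weight $u_0$. The initial form of $\chi\circ f_2^2$ is $\chi''=1/(\chi(1+\chi))$. We find that
\[
J(\chi)\,J(\chi'')\,(1+\chi)^{a}(1+\chi'')^{a'}
\]
is a monomial, up to a constant, for some integers $a,a'$. But this function vanishes at $\chi=-1/2$, a contradiction.
\end{example}

\begin{example}
The cubic Cremona transformation $g_1$ of $\PP^3$ is the recurrence
\[
x_{n+3}=\frac{x_n\,(x_{n+1}+1)}{x_{n+1}\,(x_{n+1}-1)} .
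\]
Its dynamical degree, close to $1.57$, is the inverse of the positive root of
\[
t^2+t^4+t^5+t^6+2t^7+3t^9+2t^{10}+3t^{11}+5t^{12}+\dots=1 .
\]
As this number is transcendental, $g_1$ has no AS model.
\end{example}

\end{document}
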